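\documentclass{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}[remark]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Nb}{\overline{N}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Twisted Horospherical Integrals]{Twisted Horospherical Integrals and Fourier Coefficients of Cusp Forms on Tube Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound twisted integrals along horospherical orbits in $\Gamma\backslash G$, for an arbitrary semisimple group $G$, with an explicit exponent that does not depend on $\Gamma$. As an application we improve Hecke's bound for the Fourier coefficients of Hermitian and quaternion Hermitian cusp forms by a power of the determinant that grows linearly with the degree.
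\end{abstract}

\maketitle

\section{Introduction}

A Fourier coefficient of an automorphic form is an integral against a character along a closed unipotent orbit. Bounding the integrand by its absolute value gives Hecke's bound, and it is a classical problem to do better. Outside of ${\rm GL}_n$ the coefficients are rarely determined by Hecke eigenvalues. One therefore looks for cancellation that has a geometric origin, and then there is no need for the orbit to be closed or for the lattice to be arithmetic.

Let $G$ be a connected semisimple Lie group with finite center and let $\g=\bigoplus_{j\in\mathbb{Z}}\g_j$ be a grading of its Lie algebra. We write $a_t$, $t>0$, for the one-parameter subgroup that acts on $\g_j$ by $t^j$. Its horospherical subgroup is $N=\exp(\bigoplus_{j>0}\g_j)$, and the unipotent radical of every parabolic subgroup is of this form. Put $\varrho=\sum_{j>0}j\dim\g_j$. A non-zero linear form $\xi$ on $\g_1$ defines a homomorphism $\chi\colon N\to\RR$ by $\chi(\exp(\sum_j X_j))=\xi(X_1)$. Given a lattice $\Gamma\subseteq G$, a smooth function $\varphi$ on $\Gamma\backslash G$ and a weight $w\in\mathcal{C}_c^{\infty}(N)$, we ask for an estimate
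\begin{equation}
	L^{-\varrho}\int_N\varphi(xn)\,e(-\chi(n))\,w(a_L^{-1}na_L)\,dn\ll L^{-\kappa+\epsilon}\,\mathcal{S}_{\ell}(\varphi) \label{eq:goal}
\end{equation}
as $L\to\infty$. Here $\mathcal{S}_{\ell}$ is an $L^2$-Sobolev norm. Hecke's bound corresponds to $\kappa=0$ and square-root cancellation to $\kappa=\varrho/2$.

For $G={\rm SL}_2(\RR)$ the first estimate of this kind on compact quotients is due to Venkatesh \cite{Ve}, with an exponent depending on the spectral gap of $\Gamma$. As reported in \cite{FFT}, he conjectured that the spectral gap should play no role. This was confirmed by Tanis and Vishe \cite{TV} and by Flaminio, Forni and Tanis \cite{FFT}. The latter obtain $\kappa=\frac{1}{6}$, which matches Good's bound \cite{Go} for Fourier coefficients. For larger groups Venkatesh's method was developed in \cite{Mc, Ka}. It rests on a rate of mixing, so the exponent again involves the spectral gap, and it is small even when $\varrho$ is large. Two questions thus present themselves. Can $\kappa$ always be taken independent of $\Gamma$? Can it be a fixed proportion of $\varrho$ when the rank grows?

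We answer the first question for all $G$, $N$ and $\xi$, and the second one for several classical families. The exponent is expressed through the trilinear form
\begin{equation}
	\tau_{\xi}(U,X,Y)=\xi([[U,X],Y]) \text{ for } U\in\g_{-1} \text{ and } X,Y\in\g_1. \label{eq:tau}
\end{equation}
Let $\lambda(\xi)$ be the supremum of all $\lambda$ such that
\begin{equation}
	\Vol\{(U,X)\in\g_{-1}\times\g_1\colon \Vert U\Vert,\Vert X\Vert\leq 1,\ \Vert\tau_{\xi}(U,X,\cdot)\Vert\leq\delta\}\ll\delta^{\lambda} \label{eq:lambda}
\end{equation}
as $\delta\to 0$. We prove the following.

\begin{theorem}\label{th:main}
Let $\Gamma\subseteq G$ be a lattice, let $\mathcal{X}\subseteq\Gamma\backslash G$ be compact and let $\epsilon>0$. There is $\ell\in\mathbb{N}$ such that \eqref{eq:goal} holds with
\begin{equation*}
	\kappa=\frac{\lambda(\xi)}{10}\geq\frac{1}{10},
\end{equation*}
uniformly in $\varphi$, in $L\geq 1$ and in all $x$ with $xa_L\in\mathcal{X}$.
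\end{theorem}

If $\Gamma$ is cocompact, there is no condition on $x$. The number $\lambda(\xi)$ is often comparable to $\dim\g_1$. For example, if $N\cong{\rm Mat}_{r\times r}(\RR)$ in $G={\rm SL}_{2r}(\RR)$ and $\xi$ is the trace, then $\kappa>\varrho/20$ for every $r$. A mean square version of the theorem, which is uniform in $\Gamma$ and also covers base points high in the cusp, is Theorem~\ref{th:mean}.

\begin{remark}
We do not expect the constant $\frac{1}{10}$ to be optimal, and for ${\rm SL}_2(\RR)$ our exponent is weaker than those of \cite{TV, FFT}. Further, for non-abelian $N$ our argument only produces cancellation from $\g_1$. On the other hand, no saving proportional to $\varrho$ can hold for all groups, see Remark~\ref{rem:lorentz}.
\end{remark}

Our application concerns holomorphic cusp forms $F$ of weight $k$ on a tube domain of rank $r$ and dimension $d$. Here one seeks bounds
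\begin{equation}
	c_F(T)\ll_{F,\epsilon}(\det T)^{\frac{k}{2}-\eta+\epsilon} \label{eq:eta}
\end{equation}
for all Fourier coefficients. The size of the coefficients on average corresponds to $\eta=\frac{d}{2r}$, compare \cite{RS}. Most published work deals with Siegel modular forms. In general degree the Rankin--Selberg method \cite{BR} and the Fourier--Jacobi expansion \cite{BK} lead to savings of order $1/r$, and for degree two we refer to \cite{Ki, Ko, WY}. Hermitian forms of degree two are treated in \cite{KR}. For Hermitian and quaternion Hermitian forms of large degree we are not aware of any bound in which $\eta$ grows with $r$. In Theorem~\ref{th:tube} we establish \eqref{eq:eta} with
\begin{equation*}
	\eta=\frac{2r-1}{60},\quad \eta=\frac{4r-5}{60}\quad\text{and}\quad\eta=\frac{2}{9}
\end{equation*}
for Hermitian forms, for quaternion Hermitian forms and for the exceptional domain respectively. In the two infinite families this is asymptotically one fifteenth of $\frac{d}{2r}$, so the growth in $r$ has the best possible order.

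\section{Outline of the Proof}\label{sec:outline}

Suppose for this discussion that $N$ is abelian and that $\Gamma$ is cocompact. Write $L=R^5$. The orbit in \eqref{eq:goal} passes through a typical ball in $\Gamma\backslash G$ many times, and we call these passages sheets. Two sheets are displaced from each other by some $U\in\g_{-1}$. Flowing by $a_L$ shrinks the orbit to unit size, and this shows that the displacements are $R^{-5}$-separated. We need no other information about $\Gamma$.

We cut the orbit into pieces of length $R^3$ and compare sheets with $\Vert U\Vert\leq R^{-4}$. About $R^{\varrho}$ sheets lie this close to a given one, and $\varphi$ looks the same on all of them. The character does not look the same. If we move by $X\in\g_1$ along one sheet, the frequency of the character on the other one changes by approximately $\tau_{\xi}(U,X,\cdot)$. One function cannot correlate with many different frequencies. It therefore suffices to bound the probability that two frequencies agree to within $R^{-2}$, which is the resolution allowed by stationary phase. After rescaling $U$ and $X$ this probability is the volume in \eqref{eq:lambda} with $\delta=R^{-1}$. The powers of $R$ are chosen so that the spacing of the sheets and the error in the linear approximation are both invisible at this resolution.

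Technically the comparison is the computation of the norm of a Poincar\'e series. For a closed orbit the pairs of sheets are the elements of Kloosterman sets. We use no cancellation in Kloosterman sums, and we count these sets only on average over the moduli, as is done in \cite{As} for density theorems. Cutting the orbit and applying the Cauchy--Schwarz inequality goes back to \cite{Ve}. The count of close returns plays the part of the average width in \cite{FFT}, and it resembles C\'ordoba's $L^2$-argument \cite{Co} for the Kakeya maximal function.

For tube domains $\tau_{\xi}(U,X,\cdot)$ is the Jordan product $U\circ X$. The volume in \eqref{eq:lambda} is then an integral over the eigenvalues of $U$, which we estimate using a Pfaffian identity of Schur. A final difficulty is that the index $T$ of a Fourier coefficient may be very skew. The orbit then clusters, and we lose a factor $\mathcal{M}$ that measures the skewness. But a skew $T$ has about $\mathcal{M}$ equivalent indices of comparable size, so that Parseval's identity gains $\mathcal{M}^{1/2}$. The two bounds combine to give a saving for all $T$.

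\section{Notation}

We write $e(x)=e^{2\pi ix}$. All finite dimensional real vector spaces carry fixed Euclidean norms. Until the end of Section~\ref{sec:poincare} implied constants may depend on $G$, the grading, $\xi$ and all data declared to be fixed, but never on $\Gamma$.

\subsection{Gradings and Decompositions}

Let $\Nb=\exp(\bigoplus_{j<0}\g_j)$, let $M$ be the connected subgroup with Lie algebra $\g_0$ and put $Q=M\Nb$. Multiplication $N\times Q\to G$ is a diffeomorphism onto an open subset. Taking the component of the logarithm in degree $\pm1$ defines homomorphisms
\begin{equation*}
	X\colon N\to\g_1 \quad\text{and}\quad U\colon\Nb\to\g_{-1}.
\end{equation*}
Thus $\chi(n)=\xi(X(n))$. We abbreviate
\begin{equation*}
	g^{[t]}=a_tga_t^{-1}.
\end{equation*}
For $t>1$ this expands $N$, fixes $M$ and contracts $\Nb$. Note that $\chi(n^{[t]})=t\chi(n)$ and $U(\bar{n}^{[t]})=t^{-1}U(\bar{n})$. Elements of a Lie algebra act on functions as left invariant vector fields.

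\subsection{Measures and Norms}

On $N$ and $\Nb$ we use Lebesgue measure in exponential coordinates, and on $Q$ a right Haar measure $dq$. The Haar measure of $G$ is normalized to be $dn\,dq$ on $NQ$. We have
\begin{equation}
	d(n^{[t]})=t^{\varrho}dn,\quad d(\bar{n}^{[t]})=t^{-\varrho}d\bar{n}\quad\text{and}\quad d(q^{[t]})=t^{-\varrho}dq. \label{eq:jac}
\end{equation}

Let $\Gamma\subseteq G$ be a discrete subgroup. Fix a basis of $\g$ consisting of homogeneous elements. Then $\mathcal{S}_{\ell}(\varphi)$ is the sum of $\Vert\mathcal{D}\varphi\Vert_{L^2(\Gamma\backslash G)}$ over all monomials $\mathcal{D}$ of degree at most $\ell$ in this basis.

We identify Radon measures on $\Gamma\backslash G$ with left $\Gamma$-invariant Radon measures $\nu$ on $G$. Fix a compact symmetric neighborhood $\mathcal{B}$ of the identity in $G$ and put
\begin{equation*}
	D(\nu)=\sup_{g\in G}\nu(g\mathcal{B}),
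\end{equation*}
where $\nu(g\mathcal{B})$ is computed on $G$. For any fixed compact $\mathcal{B}'\subseteq G$ we have $\nu(g\mathcal{B}')\ll D(\nu)$.

Finally, for fixed $w\in\mathcal{C}_c^{\infty}(N)$ we set
\begin{equation*}
	\mathcal{I}_L\varphi(z)=\int_N\varphi(zna_L^{-1})\,e(-L\chi(n))\,w(n)\,dn.
\end{equation*}
The left hand side of \eqref{eq:goal} equals $\mathcal{I}_L\varphi(xa_L)$.

\subsection{Jordan Algebras and Tube Domains}\label{sec:jordan}

Our reference is \cite{FK}. Let $J$ be a simple Euclidean Jordan algebra of rank $r\geq2$, with product $\circ$, unit $\mathbf{1}$, inner product $(X,Y)=\tr(X\circ Y)$ and positive cone $\Omega$. A Jordan frame $\mathbf{e}_1,\ldots,\mathbf{e}_r$ gives the orthogonal Peirce decomposition $J=\bigoplus_{i\leq l}J_{il}$. The spaces $J_{ii}$ are lines, and the spaces $J_{il}$ with $i<l$ have a common dimension $\alpha$. Hence
\begin{equation*}
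	d=\dim J=r+\alpha\frac{r(r-1)}{2}.
\end{equation*}
Hermitian matrices over $\RR$, $\mathbb{C}$ and $\mathbb{H}$ have $\alpha=1,2,4$, and the exceptional algebra has $(r,\alpha)=(3,8)$. Multiplication by $\sum_i\mu_i\mathbf{e}_i$ acts on $J_{il}$ by the scalar $\frac{1}{2}(\mu_i+\mu_l)$. Every element of $J$ has this form for some frame, and Lebesgue measure on $J$ induces a constant multiple of $\prod_{i<l}\vert\mu_i-\mu_l\vert^{\alpha}d\mu$ on the eigenvalues \cite[Theorem~VI.2.3]{FK}.

The Lie algebra of the automorphism group of the tube domain $\mathcal{H}=J+i\Omega$ is graded as $\g_{-1}\oplus\g_0\oplus\g_1$, see \cite[Chapter~X]{FK}. Here $N$ acts by translations, $a_t$ acts by $Z\mapsto tZ$, and $M$ acts linearly on $J$ and transitively on $\Omega$. Both $\g_{1}$ and $\g_{-1}$ are identified with $J$, and $[[U,X],Y]$ is a non-zero constant multiple of
\begin{equation*}
	(X\circ U)\circ Y+(Y\circ U)\circ X-(X\circ Y)\circ U.
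\end{equation*}
The three terms have the same trace. Thus for $\xi=\tr$ the form $\tau_{\xi}$ is a non-zero multiple of
\begin{equation*}
	\tau_J(U,X,Y)=(U\circ X,Y).
\end{equation*}

\section{On the Sublevel Sets of Trilinear Forms}

Let $\tau$ be a trilinear form on $E_1\times E_2\times E_3$. We put
\begin{equation*}
	V_{\tau}(\delta)=\Vol\{(U,X)\in E_1\times E_2\colon\Vert U\Vert,\Vert X\Vert\leq1,\ \Vert\tau(U,X,\cdot)\Vert\leq\delta\}
\end{equation*}
and let $\lambda(\tau)$ be the supremum of all $\lambda$ with $V_{\tau}(\delta)\ll\delta^{\lambda}$ as $\delta\to0$. By homogeneity this does not depend on the norms. In this notation $\lambda(\xi)=\lambda(\tau_{\xi})$.

\begin{lemma}\label{lm:restrict}
If $\tau'$ is the restriction of $\tau$ to a product of subspaces $E_1'\times E_2'\times E_3'$, then $\lambda(\tau)\geq\lambda(\tau')$.
\end{lemma}
\begin{proof}
We restrict one variable at a time. Shrinking $E_3$ can only increase $V_{\tau}(\delta)$. To shrink $E_2$, write $X=X'+X''$ with $X'\in E_2'$ and $X''\perp E_2'$. For given $U$ and $X''$, the difference $Z$ of two admissible values of $X'$ satisfies $\Vert Z\Vert\leq2$ and $\Vert\tau(U,Z,\cdot)\Vert\leq2\delta$. So the set of admissible $X'$ is contained in a translate of the set of these $Z$. Rescaling $Z$ and integrating over $U$ and $X''$ gives $V_{\tau}(\delta)\ll V_{\tau'}(\delta)$. The same argument applies to $E_1$.
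\end{proof}

\begin{lemma}\label{lm:one}
For every grading and every $\xi\neq0$ we have $\lambda(\xi)\geq1$.
\end{lemma}
\begin{proof}
Let $B$ be the Killing form and write $\xi=B(U,\cdot)$ with $U\in\g_{-1}$. Since $U$ is nilpotent, the Jacobson--Morozov theorem provides $X\in\g$ with $[U,[U,X]]=-2U$. Comparing degrees, we may take $X\in\g_1$. Then
\begin{equation*}
	\tau_{\xi}(U,X,Y)=B([U,[U,X]],Y)=-2\xi(Y).
\end{equation*}
Hence $\tau_{\xi}$ has a non-zero restriction $\tau'$ to a product of three lines. For such a form $V_{\tau'}(\delta)\ll\delta\log(1/\delta)$, and we apply Lemma~\ref{lm:restrict}.
\end{proof}

For Jordan algebras of large rank the $d$ conditions expressing that $U\circ X$ is small turn out to be almost independent.

\begin{prop}\label{prop:jordan}
In the notation of Section~\ref{sec:jordan} we have
\begin{equation*}
	\lambda(\tau_J)\geq\lambda_J:=d-(\alpha-1)\lfloor r/2\rfloor.
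\end{equation*}
\end{prop}
\begin{proof}
Let $0<\delta<\frac{1}{2}$. If $U$ has eigenvalues $\mu_1,\ldots,\mu_r$, then by the Peirce decomposition the set of $X$ with $\Vert X\Vert\leq1$ and $\Vert U\circ X\Vert\leq\delta$ has volume
\begin{equation*}
	\ll\prod_i\frac{\delta}{\delta+\vert\mu_i\vert}\prod_{i<l}\left(\frac{\delta}{\delta+\vert\mu_i+\mu_l\vert}\right)^{\alpha}.
\end{equation*}
Put $z_l=\mu_l+\sqrt{-1}\,\delta$. Integrating over $U$ we obtain
\begin{equation}
	V_{\tau_J}(\delta)\ll\delta^d\int_{[-1,1]^r}\Big\vert\prod_{i<l}\frac{z_i-z_l}{z_i+z_l}\Big\vert^{\alpha}\prod_i\frac{d\mu_i}{\vert z_i\vert}. \label{eq:eigen}
\end{equation}
For even $r$ we have Schur's identity \cite[Section~III.8]{Ma}
\begin{equation*}
	\prod_{i<l}\frac{z_i-z_l}{z_i+z_l}={\rm Pf}\left(\frac{z_i-z_l}{z_i+z_l}\right)_{1\leq i,l\leq r}.
\end{equation*}
For odd $r$ we use it with an additional variable $z_{r+1}=0$, for which all new quotients are $\pm1$. In both cases the product is a signed sum of $O(1)$ terms of the form $\prod_{\{i,l\}}\frac{z_i-z_l}{z_i+z_l}$, where $\{i,l\}$ runs over $\lfloor r/2\rfloor$ disjoint pairs. For each such term the integral in \eqref{eq:eigen} factors. An unpaired variable contributes $O(\log(1/\delta))$. For a pair we use $\vert\frac{z_1-z_2}{z_1+z_2}\vert\leq\delta^{-1}$ and $\vert z_1-z_2\vert\leq\vert z_1\vert+\vert z_2\vert$ to get
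\begin{align*}
	\int_{[-1,1]^2}\Big\vert\frac{z_1-z_2}{z_1+z_2}\Big\vert^{\alpha}\frac{d\mu_1d\mu_2}{\vert z_1z_2\vert}&\leq\delta^{1-\alpha}\int_{[-1,1]^2}\left(\frac{1}{\vert z_1\vert}+\frac{1}{\vert z_2\vert}\right)\frac{d\mu_1d\mu_2}{\vert z_1+z_2\vert}\\
	&\ll\delta^{1-\alpha}\log(1/\delta)^2.
\end{align*}
Altogether $V_{\tau_J}(\delta)\ll\delta^{\lambda_J}\log(1/\delta)^r$.
\end{proof}

\begin{example}
Let $G={\rm SL}_{2r}(\mathbb{F})$ with $\mathbb{F}\in\{\RR,\mathbb{C},\mathbb{H}\}$, graded by $r\times r$ blocks, and let $\xi=\Re\tr$. Then $\tau_{\xi}(U,X,Y)=-\Re\tr(XUY+YUX)$. On the algebra $J$ of Hermitian matrices this restricts to a multiple of $\tau_J$, so that $\lambda(\xi)\geq\lambda_J$. For $\mathbb{F}=\RR$ we find $\lambda(\xi)\geq\frac{r(r+1)}{2}>\frac{\varrho}{2}$. In the other two cases $\lambda(\xi)\geq\frac{\varrho}{2}-O(r)$.
\end{example}

\section{Analytic Preliminaries}

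We start by describing how an element of $Q$ with small $\Nb$-part is moved past an element of $N$.

\begin{lemma}\label{lm:shear}
Let $p=m\bar{n}\in Q$ and $n\in N$ range over fixed relatively compact open sets. There are $s_0>0$ and smooth functions $\mathbf{n}=\mathbf{n}(s,p,n)\in N$ and $\mathbf{p}=\mathbf{p}(s,p,n)\in Q$, defined for $0\leq s\leq s_0$ and bounded together with all their derivatives, such that
\begin{equation}
	p^{[1/s]}\,n=\mathbf{n}\,\mathbf{p}^{[1/s]} \text{ for } 0<s\leq s_0. \label{eq:swap}
\end{equation}
The $M$-component $\mathbf{m}$ of $\mathbf{p}$ satisfies
\begin{equation}
	\mathbf{m}=m\exp\big(s[U(\bar{n}),X(n)]+O(s^2)\big), \label{eq:m}
\end{equation}
and all its derivatives of positive order with respect to $n$ are $O(s)$. For $Y\in\g_1$, acting in the variable $n$, we have
\begin{equation}
	Y\chi(\mathbf{n})=\xi(\Ad(\mathbf{m})Y). \label{eq:freq}
\end{equation}
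\end{lemma}
\begin{proof}
In exponential coordinates $\bar{n}^{[1/s]}$ and $n^{[s]}$ are polynomials in $s$ without constant term. Hence $p^{[1/s]}n$ and $pn^{[s]}$ extend smoothly to $s=0$, where they take the values $mn$ and $p$. These lie in compact subsets of the open set $NQ$. For small $s$ we can therefore define $\mathbf{n}$ as the $N$-component of $p^{[1/s]}n$ and $\mathbf{p}$ as the $Q$-component of $pn^{[s]}$. The two elements are conjugate under $a_s$, and \eqref{eq:swap} follows.

Next we write
\begin{equation*}
	pn^{[s]}=m\exp\big(s\Ad(\bar{n})X(n)+O(s^2)\big)\bar{n}.
\end{equation*}
The component of $\Ad(\bar{n})X(n)$ in $\g_0$ is $[U(\bar{n}),X(n)]$, which gives \eqref{eq:m}. The claim on the derivatives holds because $\mathbf{m}$ is smooth and independent of $n$ at $s=0$.

Finally, put $q=\mathbf{p}^{[1/s]}$. Then $p^{[1/s]}n\exp(tY)=\mathbf{n}\exp(t\Ad(q)Y)q$. The component of $\Ad(q)Y$ in $\bigoplus_{j>0}\g_j$ is $\Ad(\mathbf{m})Y$. Differentiating at $t=0$ proves \eqref{eq:freq}.
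\end{proof}

The next lemma is a form of the principle of non-stationary phase that makes no assumption on the critical set. Let $Y_1,Y_2,\ldots$ be an orthonormal basis of $\g_1$.

\begin{lemma}\label{lm:phase}
Fix $0<\epsilon<1$, $A\in\mathbb{N}$ and a compact subset of $N$. Let $R\geq1$, let $\beta\in\mathcal{C}^A(N)$ be supported in this set, and let $\Theta$ be smooth and real valued near ${\rm supp}(\beta)$. Put $\theta=(Y_i\Theta)_i$. Suppose that the derivatives of $\beta$ of orders $0,\ldots,A$ are $O(1)$ and that the derivatives of $\theta$ of orders $1,\ldots,A$ are $O(R^2)$. Then
\begin{equation*}
	\int_N\beta(n)e(\Theta(n))dn\ll\Vol\{n\in{\rm supp}(\beta)\colon\Vert\theta(n)\Vert\leq2R^{1+\epsilon}\}+R^{-2\epsilon A}.
\end{equation*}
\end{lemma}
\begin{proof}
Put $\vartheta=R^{-1-\epsilon}\theta$. Choose a smooth function $\zeta$ that vanishes on the unit ball and equals $1$ outside the ball of radius $2$. The contribution of $\beta\cdot(1-\zeta(\vartheta))$ is bounded by the stated volume. On the support of $\zeta(\vartheta)$ the operator
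\begin{equation*}
	\mathcal{L}=\frac{1}{2\pi iR^{1+\epsilon}}\sum_l\frac{\vartheta_l}{\Vert\vartheta\Vert^2}Y_l
\end{equation*}
fixes $e(\Theta)$. By the chain rule, the derivatives of order $j\leq A$ of $\beta$, of $\zeta(\vartheta)$ and of $\vartheta_l/\Vert\vartheta\Vert^2$ are $O(R^{j(1-\epsilon)})$ on this set. The fields $Y_l$ preserve Haar measure. Integrating by parts $A$ times, we bound the remaining integral by $O(R^{-A(1+\epsilon)}R^{A(1-\epsilon)})$.
\end{proof}

We also need a standard way of replacing a point by a smooth average.

\begin{lemma}\label{lm:reproduce}
For every $A\in\mathbb{N}$ there are finitely many functions $\phi_i\in\mathcal{C}_c^A(Q)$ and monomials $\mathcal{D}_i$ in our basis of $\bigoplus_{j\leq0}\g_j$ such that
\begin{equation*}
	h(1)=\sum_i\int_Q\mathcal{D}_ih(q)\,\phi_i(q)\,dq \text{ for all } h\in\mathcal{C}^{\infty}(Q).
\end{equation*}
\end{lemma}
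\begin{proof}
On $\RR$ multiply $\max(t,0)^{A+1}/(A+1)!$ by a smooth cut-off that equals $1$ near $0$. The result lies in $\mathcal{C}_c^A(\RR)$, and its derivative of order $A+2$ differs from the Dirac mass by an element of $\mathcal{C}_c^{\infty}(\RR)$. We take a tensor product of these identities in a chart around $1\in Q$. It remains to note that every coordinate derivative is a combination of left invariant operators with smooth coefficients.
\end{proof}

\section{On the Norm of Certain Poincar\'e Series}\label{sec:poincare}

\subsection{Definition and Statement}

In this section we fix $0<\epsilon<1$, an integer $A\geq\dim(\g_1)/(2\epsilon)$, a function $\phi\in\mathcal{C}_c^A(Q)$ and a compact set $N_0\subseteq N$. We also fix a bounded subset $\mathcal{W}\subseteq\mathcal{C}_c^{\infty}(N)$. This means that its elements have a common compact support and uniformly bounded derivatives of each order. The parameter $R$ is assumed to be large in terms of these data.

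For $v\in\mathcal{W}$ we define a function $f_v$ on $G$, supported in $NQ$, by
\begin{equation*}
	f_v(nq^{[R]})=v(n)\,e(-R^3\chi(n))\,\phi(q).
\end{equation*}
Suppose that a measurable family $(v_u)_{u\in N_0}$ in $\mathcal{W}$ is given. For $\Phi\in L^2(\Gamma\backslash G)$ we set
\begin{equation*}
	\mathcal{P}\Phi(z,u)=\int_G\Phi(zua_{R^{-2}}\,g)f_{v_u}(g)\,dg.
\end{equation*}
This is the integral of $\Phi$ against the Poincar\'e series of a translate of $f_{v_u}$. The rest of the section is devoted to the following large sieve inequality.

\begin{prop}\label{prop:sieve}
For every discrete subgroup $\Gamma$ and every Radon measure $\nu$ on $\Gamma\backslash G$ we have
\begin{equation*}
	\int_{\Gamma\backslash G}\int_{N_0}\vert\mathcal{P}\Phi(z,u)\vert^2du\,d\nu(z)\ll D(\nu)\,R^{-2\varrho}\,V_{\tau_{\xi}}(R^{\epsilon-1})\,\Vert\Phi\Vert_2^2.
\end{equation*}
\end{prop}

\subsection{A Single Inner Product}

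For $C\geq1$ and $U\in\g_{-1}$ we put
\begin{equation*}
	\omega_C(U)=\Vol\{X\in\g_1\colon\Vert X\Vert\leq C,\ \Vert\tau_{\xi}(U,X,\cdot)\Vert\leq CR^{\epsilon-1}\}.
\end{equation*}

\begin{lemma}\label{lm:gram}
There are $C\geq1$ and compact symmetric neighborhoods $N_1\subseteq N$, $M_1\subseteq M$ and $\Nb_1\subseteq\Nb$ of the identity, all independent of $R$, with the following property. For $v,v'\in\mathcal{W}$ and $h\in G$ the integral
\begin{equation*}
	\mathcal{K}_{v,v'}(h)=\int_Gf_v(g)\overline{f_{v'}(hg)}\,dg
\end{equation*}
vanishes unless $h=n_0m\bar{n}^{[R]}$ with $n_0\in N_1$, $m\in M_1$ and $\bar{n}\in\Nb_1$. In that case
\begin{equation*}
	\mathcal{K}_{v,v'}(h)\ll R^{-\varrho}\,\omega_C(U(\bar{n})).
\end{equation*}
\end{lemma}
\begin{proof}
Put $s=1/R$. If the integral is non-zero, then $h=n'(q'q^{-1})^{[R]}n^{-1}$ with $n,n',q,q'$ in fixed compact sets. By Lemma~\ref{lm:shear} we can write $h=n_0p^{[R]}$ with $n_0$ and $p=m\bar{n}$ in fixed compact sets. This is the first claim.

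We apply Lemma~\ref{lm:shear} once more, now to $p$ and to $n$ near the support of $v$. It gives $hnq^{[R]}=n_0\mathbf{n}\,(\mathbf{p}q)^{[R]}$. Using \eqref{eq:jac} we find
\begin{equation*}
	\vert\mathcal{K}_{v,v'}(h)\vert=R^{-\varrho}\,\Big\vert\int_N\beta(n)e(\Theta(n))dn\Big\vert,
\end{equation*}
where
\begin{equation*}
	\beta(n)=v(n)\overline{v'(n_0\mathbf{n})}\int_Q\phi(q)\overline{\phi(\mathbf{p}q)}dq\quad\text{and}\quad\Theta(n)=R^3(\chi(\mathbf{n})-\chi(n)).
\end{equation*}
The derivatives of $\beta$ up to order $A$ are bounded. By \eqref{eq:freq} the vector $\theta=(Y_i\Theta)_i$, viewed as a linear form on $\g_1$, is
\begin{equation*}
	\theta=R^3(\xi\circ\Ad(\mathbf{m})-\xi).
\end{equation*}
Its derivatives are $O(R^3s)=O(R^2)$. Lemma~\ref{lm:phase} therefore yields
\begin{equation}
	\mathcal{K}_{v,v'}(h)\ll R^{-\varrho}\big(\Vol(\mathcal{Z})+R^{-\dim\g_1}\big), \label{eq:after_phase}
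\end{equation}
where $\mathcal{Z}$ is the set of $n\in{\rm supp}(v)$ with $\Vert\xi\circ\Ad(\mathbf{m})-\xi\Vert\leq2R^{\epsilon-2}$.

Write $\xi_m=\xi\circ\Ad(m)$. According to \eqref{eq:m} we have
\begin{equation*}
	\xi\circ\Ad(\mathbf{m})=\xi_m+s\cdot\xi_m\circ\ad[U(\bar{n}),X(n)]+O(s^2).
\end{equation*}
We may assume that $\mathcal{Z}$ is not empty. Then $\xi_m=\xi+O(s)$, and consequently
\begin{equation*}
	\xi\circ\Ad(\mathbf{m})=\xi_m+s\cdot\tau_{\xi}(U(\bar{n}),X(n),\cdot)+O(s^2).
\end{equation*}
Subtracting these identities for two points $n,n'\in\mathcal{Z}$ shows that
\begin{equation*}
	\Vert\tau_{\xi}(U(\bar{n}),X(n)-X(n'),\cdot)\Vert\ll R^{\epsilon-1}.
\end{equation*}
All exponential coordinates of points in $\mathcal{Z}$ are bounded. Fixing $n'$, we conclude that $\Vol(\mathcal{Z})\ll\omega_C(U(\bar{n}))$ for a suitable $C$. The second term in \eqref{eq:after_phase} satisfies the same bound, since the set defining $\omega_C(U(\bar{n}))$ contains a ball of radius $\gg R^{-1}$.
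\end{proof}

\subsection{Averaging over the Close Returns}

We now count the pairs $(z,u)$ that can produce a non-zero inner product. Put
\begin{equation*}
	\mathcal{E}=\Nb_1M_1N_1^{[R^{-2}]}.
\end{equation*}

\begin{lemma}\label{lm:count}
For every $g\in G$ we have
\begin{equation*}
	\int_G\Vol\{u\in N_0\colon zu\in g\mathcal{E}\}\,d\nu(z)\ll D(\nu)R^{-2\varrho}.
\end{equation*}
\end{lemma}
\begin{proof}
The integrand vanishes unless $z\in g\mathcal{E}N_0^{-1}$. Since $\mathcal{E}N_0^{-1}$ lies in a compact set independent of $R$, these $z$ have measure $O(D(\nu))$. Now fix $z$ and suppose that $zu=gqn$ and $zu'=gq'n'$ with $q,q'\in Q$ and $n,n'\in N_1^{[R^{-2}]}$. Then $qnu^{-1}u'=q'n'$. As $Q\cap N$ is trivial, this forces $u^{-1}u'=n^{-1}n'\in(N_1N_1)^{[R^{-2}]}$. By \eqref{eq:jac} the integrand is $O(R^{-2\varrho})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sieve}]
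We write $\mathbf{z}=(z,u)\in G\times N_0$, $d\mathbf{z}=du\,d\nu(z)$ and $y=zua_{R^{-2}}$, and similarly for $\mathbf{z}'$. Let $c$ be a bounded measurable function of compact support on $\Gamma\backslash G\times N_0$. We form the Poincar\'e series
\begin{equation*}
	P_c(g)=\int_{G\times N_0}c(\mathbf{z})f_{v_u}(y^{-1}g)\,d\mathbf{z}.
\end{equation*}
Unfolding shows that
\begin{equation*}
	\int_{\Gamma\backslash G\times N_0}c(\mathbf{z})\mathcal{P}\Phi(\mathbf{z})\,d\mathbf{z}=\int_{\Gamma\backslash G}\Phi(g)P_c(g)\,dg
\end{equation*}
and that
\begin{equation*}
	\Vert P_c\Vert_2^2=\int_{\Gamma\backslash G\times N_0}\int_{G\times N_0}c(\mathbf{z})\overline{c(\mathbf{z}')}K(\mathbf{z},\mathbf{z}')\,d\mathbf{z}'d\mathbf{z},
\end{equation*}
with $K(\mathbf{z},\mathbf{z}')=\mathcal{K}_{v_u,v_{u'}}(y'^{-1}y)$. The function $\vert K\vert$ is symmetric and invariant under the diagonal action of $\Gamma$. From $2\vert c(\mathbf{z})c(\mathbf{z}')\vert\leq\vert c(\mathbf{z})\vert^2+\vert c(\mathbf{z}')\vert^2$ we obtain $\Vert P_c\Vert_2^2\leq\Sigma\cdot\Vert c\Vert_2^2$, where
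\begin{equation*}
	\Sigma=\sup_{\mathbf{z}}\int_{G\times N_0}\vert K(\mathbf{z},\mathbf{z}')\vert\,d\mathbf{z}'.
\end{equation*}
By duality the left hand side in the proposition is at most $\Sigma\cdot\Vert\Phi\Vert_2^2$.

Suppose that $K(\mathbf{z},\mathbf{z}')\neq0$ and write $y'^{-1}y=n_0m\bar{n}^{[R]}$ as in Lemma~\ref{lm:gram}. Solving for $z'u'=y'a_{R^2}$ gives
\begin{equation*}
	z'u'=zu\,(\bar{n}^{-1})^{[1/R]}\,m^{-1}\,(n_0^{-1})^{[R^{-2}]}.
\end{equation*}
Consider the set $\bar{n}^{-1}\Nb_1^{[R]}$. It has volume $\asymp R^{-\varrho}$ and lies in a compact set $\Nb_2$ independent of $R$. Each of its elements $\bar{o}$ satisfies
\begin{equation*}
	z'u'\in zu\,\bar{o}^{[1/R]}\mathcal{E}\quad\text{and}\quad U(\bar{o})=-U(\bar{n})+O(R^{-1}).
\end{equation*}
The second relation implies $\omega_C(U(\bar{n}))\leq\omega_{C'}(U(\bar{o}))$ for some larger constant $C'$. Averaging the bound of Lemma~\ref{lm:gram} over these $\bar{o}$, we arrive at
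\begin{equation*}
	K(\mathbf{z},\mathbf{z}')\ll\int_{\{\bar{o}\in\Nb_2\colon z'u'\in zu\bar{o}^{[1/R]}\mathcal{E}\}}\omega_{C'}(U(\bar{o}))\,d\bar{o}.
\end{equation*}
We integrate this over $\mathbf{z}'$, exchange the integrals and apply Lemma~\ref{lm:count}. The result is
\begin{equation*}
	\Sigma\ll D(\nu)R^{-2\varrho}\int_{\Nb_2}\omega_{C'}(U(\bar{o}))\,d\bar{o}\ll D(\nu)R^{-2\varrho}\,V_{\tau_{\xi}}(R^{\epsilon-1}).
\end{equation*}
In the last step we have rescaled $U$ and $X$ by a constant.
\end{proof}

\section{The Main Estimate}

We can now prove the general form of our bound.

\begin{theorem}\label{th:mean}
Let $w\in\mathcal{C}_c^{\infty}(N)$ and $\epsilon>0$. There is $\ell\in\mathbb{N}$ such that
\begin{equation*}
	\int_{\Gamma\backslash G}\vert\mathcal{I}_L\varphi(z)\vert^2d\nu(z)\ll D(\nu)\,L^{-\frac{\lambda(\xi)}{5}+\epsilon}\,\mathcal{S}_{\ell}(\varphi)^2
\end{equation*}
for all $L\geq1$, all discrete subgroups $\Gamma\subseteq G$, all Radon measures $\nu$ on $\Gamma\backslash G$ and all $\varphi\in\mathcal{C}^{\infty}(\Gamma\backslash G)$. The implied constant depends only on $G$, the grading, $\xi$, $w$ and $\epsilon$.
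\end{theorem}
\begin{proof}
For bounded $L$ the Sobolev inequality on $G$ bounds $\vert\mathcal{I}_L\varphi(z)\vert^2$ by a sum of integrals of $\vert\mathcal{D}\varphi\vert^2$ over $z\mathcal{B}'$, with $\mathcal{B}'$ a fixed compact set. The claim then follows by unfolding. So we assume that $L=R^5$ is large.

We first cut the orbit into pieces. Fix $w_0\in\mathcal{C}_c^{\infty}(N)$ with integral $1$ and put
\begin{equation*}
	v_u(n)=w(un^{[R^{-2}]})\,w_0(n).
\end{equation*}
These functions lie in a bounded subset of $\mathcal{C}_c^{\infty}(N)$, and they vanish unless $u$ lies in a compact set $N_0$. Both sets can be chosen independently of $R$. By the invariance of Haar measure we have
\begin{equation*}
	\mathcal{I}_L\varphi(z)=\int_{N_0}e(-L\chi(u))\,\mathcal{J}(z,u)\,du,
\end{equation*}
where
\begin{equation*}
	\mathcal{J}(z,u)=\int_N\varphi(zua_{R^{-2}}\,n\,a_{R^{-3}})\,e(-R^3\chi(n))\,v_u(n)\,dn.
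\end{equation*}

Next we thicken each piece. Let $A$ be as in Section~\ref{sec:poincare}. We apply Lemma~\ref{lm:reproduce} to $h(q)=\varphi(gq^{[R]}a_{R^{-3}})$. For $Y\in\g_{-j}$ with $j\geq0$ one has
\begin{equation*}
	Yh(q)=R^{-4j}\,[Y\varphi](gq^{[R]}a_{R^{-3}}).
\end{equation*}
Hence
\begin{equation*}
	\varphi(ga_{R^{-3}})=\sum_i\int_Q\Phi_i(gq^{[R]})\phi_i(q)\,dq,
\end{equation*}
where $\Phi_i(g)$ is $[\mathcal{D}_i\varphi](ga_{R^{-3}})$ multiplied by a non-positive power of $R$. In particular $\Vert\Phi_i\Vert_2\leq\mathcal{S}_{\ell}(\varphi)$ if $\ell$ is the largest degree of the $\mathcal{D}_i$. Let $\mathcal{P}_i$ be the operator of Section~\ref{sec:poincare} formed with $\phi_i$ and the family $(v_u)$. In view of \eqref{eq:jac} we have
\begin{equation*}
	\mathcal{J}(z,u)=R^{\varrho}\sum_i\mathcal{P}_i\Phi_i(z,u).
\end{equation*}
The Cauchy--Schwarz inequality and Proposition~\ref{prop:sieve} now give
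\begin{equation*}
	\int_{\Gamma\backslash G}\vert\mathcal{I}_L\varphi\vert^2d\nu\ll\int_{\Gamma\backslash G}\int_{N_0}\vert\mathcal{J}(z,u)\vert^2du\,d\nu(z)\ll D(\nu)\,V_{\tau_{\xi}}(R^{\epsilon-1})\,\mathcal{S}_{\ell}(\varphi)^2.
\end{equation*}
The theorem follows from the definition of $\lambda(\xi)$ after adjusting $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $z\in G$ represent $xa_L$ and let $\nu$ be the counting measure on $\Gamma z$. Then $D(\nu)\leq\sharp(\Gamma\cap z\mathcal{B}\mathcal{B}z^{-1})$, which is bounded for $\Gamma z\in\mathcal{X}$. We apply Theorem~\ref{th:mean} and Lemma~\ref{lm:one}.
\end{proof}

\section{Applications}

\subsection{Fourier Coefficients along a Unipotent Radical}

Suppose that $\Gamma$ is discrete and that $\Gamma_N=\Gamma\cap N$ is a lattice in $N$. For a character $\psi$ of $N$ that is trivial on $\Gamma_N$ we put
\begin{equation*}
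	W_{\varphi,\psi}(g)=\int_{\Gamma_N\backslash N}\varphi(ng)\overline{\psi(n)}\,dn.
\end{equation*}
Fix a compact neighborhood $Q_0$ of the identity in $Q$.

\begin{prop}\label{prop:fourier}
Let $L\geq1$ and $m\in M$, and suppose that $\psi(n)=e(L\chi(m^{-1}nm))$ is trivial on $\Gamma_N$. Then
\begin{equation*}
	\vert W_{\varphi,\psi}(ma_L^{-1})\vert^2\ll_{\Gamma,\epsilon}\Vol(\mathcal{B}m^{-1}Q_0)\,L^{-\frac{\lambda(\xi)}{5}+\epsilon}\,\mathcal{S}_{\ell}(\varphi)^2.
\end{equation*}
\end{prop}
\begin{proof}
Choose $w$ with integral $1$. A change of variables shows that
\begin{equation*}
	W_{\varphi,\psi}(ma_L^{-1})=\int_{\Gamma_N\backslash N}\mathcal{I}_L\varphi(nm)\overline{\psi(n)}\,dn.
\end{equation*}
Let $\nu_0$ be the $N$-invariant measure on the compact orbit $\Gamma\backslash\Gamma N$ and let $\nu$ be its right translate by $m$. By the Cauchy--Schwarz inequality and Theorem~\ref{th:mean} it suffices to show that $D(\nu)\ll\Vol(\mathcal{B}m^{-1}Q_0)$.

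The average of the right translates of $\nu_0$ over $Q_0$ is the projection to $\Gamma\backslash G$ of the Haar measure on a relatively compact subset of $NQ$. It therefore has bounded density. For compact $E\subseteq G$ this gives
\begin{equation*}
	\nu_0(E)\ll\int_{Q_0}\nu_0(EQ_0q^{-1})\,dq\ll_{\Gamma}\Vol(EQ_0).
\end{equation*}
We conclude by taking $E=g\mathcal{B}m^{-1}$.
\end{proof}

For $m$ in a compact set this improves Hecke's bound by $L^{-\lambda(\xi)/10+\epsilon}$. It applies to any cusp form, holomorphic or not, and to non-abelian radicals such as Heisenberg groups.

\subsection{Holomorphic Cusp Forms on Tube Domains}

We return to the setting of Section~\ref{sec:jordan} and take $\xi=\tr$. Let $G=\mathbf{G}(\RR)$, where $\mathbf{G}$ is a simply connected group over $\QQ$ and $G$ covers the identity component of the automorphism group of $\mathcal{H}$. For $y\in\RR_{>0}^r$ let $b(y)\in M$ be the element of the standard split torus that acts on $J_{il}$ by $y_iy_l$. Its non-trivial eigencharacters on $\g_0$ are $y_i/y_l$ for $i\neq l$, each with multiplicity $\alpha$. The root spaces with $i<l$ generate a unipotent subgroup $N_M\subseteq M$.

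We assume that the torus of the $b(y)$ is defined and split over $\QQ$, and that $\Gamma\subseteq\mathbf{G}(\QQ)$ is arithmetic. This covers the Hermitian modular groups \cite{Br}, the modular groups over definite quaternion algebras \cite{Kr}, Baily's exceptional modular group \cite{Ba} and their subgroups of finite index.

Let $j(g,Z)$ be the usual factor of automorphy, for which $\det\Im(gZ)=\vert j(g,Z)\vert^{-2}\det\Im(Z)$. A holomorphic cusp form $F$ of weight $k$ for $\Gamma$ has an expansion
\begin{equation*}
	F(Z)=\sum_{T\in\Omega}c_F(T)e((T,Z)),
\end{equation*}
where $T$ runs over the lattice dual to $\Gamma_N$.

\begin{theorem}\label{th:tube}
Suppose that $\alpha\geq2$ and recall that $\lambda_J=d-(\alpha-1)\lfloor r/2\rfloor$. For all $T$ we have
\begin{equation*}
	c_F(T)\ll_{F,\epsilon}(\det T)^{\frac{k}{2}-\frac{\lambda_J}{30r}+\epsilon}.
\end{equation*}
If $T/\tr(T)$ is restricted to a compact subset of $\Omega$, then $30$ can be replaced by $10$.
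\end{theorem}

We have $\lambda_J\geq r^2-\frac{r}{2}$ for Hermitian forms, $\lambda_J\geq2r^2-\frac{5r}{2}$ for quaternion Hermitian forms and $\lambda_J=20$ for the exceptional domain. This gives the exponents stated in the introduction.

\begin{proof}
The determinant takes values in a fixed discrete subgroup of $\QQ$ on the lattice of indices. By Hecke's bound we may thus assume that $L=(\det T)^{1/r}$ is large. Put $H(T)=\vert c_F(T)\vert(\det T)^{-k/2}$. Choose $m\in M$ with $m^{\ast}T=L\cdot\mathbf{1}$, where the star denotes the adjoint. Then $\det(m\mathbf{1})=1$ and $(T,m\mathbf{1})=rL$.

The function $\varphi(g)=j(g,i\mathbf{1})^{-k}F(g\cdot i\mathbf{1})$ is a cusp form on $\Gamma\backslash G$, so all its Sobolev norms are finite. The character $\psi(n)=e((T,X(n)))$ equals $e(L\chi(m^{-1}nm))$, and the Fourier expansion gives
\begin{equation*}
	\vert W_{\varphi,\psi}(ma_L^{-1})\vert=\Vol(\Gamma_N\backslash N)\,e^{-2\pi r}H(T).
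\end{equation*}
Combining Proposition~\ref{prop:fourier} with Proposition~\ref{prop:jordan} we obtain
\begin{equation}
	H(T)^2\ll\Vol(\mathcal{B}m^{-1}Q_0)\,L^{-\frac{\lambda_J}{5}+\epsilon}. \label{eq:first}
\end{equation}
If $T/\tr(T)$ lies in a compact subset of $\Omega$, then $m$ lies in a compact subset of $M$. This proves the second assertion.

For general $T$ we use reduction theory for $\Gamma\cap M$, see \cite[Section~13]{Bo} and \cite[Chapter~II]{AMRT}. It allows us to write $m=\gamma f n_Mb(y)k_M$. Here $\gamma\in\Gamma\cap M$, the element $f$ lies in a fixed finite subset of $M\cap\mathbf{G}(\QQ)$, the element $n_M$ lies in a fixed compact subset of $N_M$, we have $y_i\gg y_{i+1}$, and $k_M$ acts as an automorphism of $J$. The factor $k_M$ can be dropped. We replace $T$ by $f^{\ast}\gamma^{\ast}T$ and $F$ by one of the finitely many forms $F(fZ)$, which is cuspidal for $f^{-1}\Gamma f$. This changes $H(T)$ and $L$ by bounded factors. After rescaling $y$ we may therefore assume that
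\begin{equation*}
	m=n_Mb,\quad b=b(y),\quad y_i\gg y_{i+1}\quad\text{and}\quad y_1\cdots y_r=1.
\end{equation*}
We measure the skewness of $T$ by
\begin{equation*}
	\mathcal{M}=\prod_{i<l}\max\Big(\frac{y_i}{y_l},\frac{y_l}{y_i}\Big)^{\alpha}\asymp\prod_{i<l}\Big(\frac{y_i}{y_l}\Big)^{\alpha}.
\end{equation*}

We first claim that
\begin{equation}
	\Vol(\mathcal{B}m^{-1}Q_0)\ll\mathcal{M}^2. \label{eq:loss}
\end{equation}
The set $n_M^{-1}Q_0$ lies in a fixed compact set $Q_1\subseteq Q$. For a small constant $c>0$ let $\mathcal{C}$ be the set of all $\exp(Y)$ with $Y\in\g_{-1}\oplus\g_0$, $\Vert Y\Vert\leq c$ and $\Vert\Ad(b^{-1})Y\Vert\leq c$. From the eigenvalues of $b$ we read off that the measure of $\mathcal{C}$ in $Q$ is $\gg(\mathcal{M}\mathcal{N})^{-1}$, where
\begin{equation*}
	\mathcal{N}=\prod_i\max(1,y_i^2)\prod_{i<l}\max(1,y_iy_l)^{\alpha}.
\end{equation*}
A maximal family of disjoint sets $\mathcal{C}q$ with $q\in Q_1$ thus has $O(\mathcal{M}\mathcal{N})$ members, and the corresponding sets $\mathcal{C}^{-1}\mathcal{C}q$ cover $Q_1$. Since $b^{-1}\mathcal{C}b$ is bounded, each $\mathcal{B}b^{-1}\mathcal{C}^{-1}\mathcal{C}q$ has volume $O(1)$ in $G$. Hence $\Vol(\mathcal{B}m^{-1}Q_0)\ll\mathcal{M}\mathcal{N}$. To bound $\mathcal{N}$ put $x_i=\log y_i$ and $x^+=\max(x,0)$. Because $\alpha\geq2$ and $rx_i=\sum_l(x_i-x_l)$ we have
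\begin{equation*}
	\log\mathcal{N}\leq(2+\alpha(r-1))\sum_ix_i^+\leq\alpha\sum_i(rx_i)^+\leq\alpha\sum_{i,l}(x_i-x_l)^+=\log\mathcal{M}.
\end{equation*}
This proves \eqref{eq:loss}.

Our second claim is that
\begin{equation}
	H(T)^2\ll\mathcal{M}^{-1}. \label{eq:gain}
\end{equation}
Fix a compact neighborhood $\mathcal{C}_0$ of the identity in $N_M$. The set $m\mathcal{C}_0m^{-1}\subseteq N_M$ has volume $\asymp\mathcal{M}$, and $\Gamma\cap N_M$ is a lattice in $N_M$. By the pigeonhole principle there are $\gg\mathcal{M}$ elements $\gamma\in\Gamma\cap N_M$ with $m^{-1}\gamma m\in\mathcal{C}_0\mathcal{C}_0^{-1}$. The indices $\gamma^{\ast}T$ are distinct, because the stabilizer of $T$ is compact and $N_M$ has no non-trivial compact subgroup. They satisfy $\vert c_F(\gamma^{\ast}T)\vert=\vert c_F(T)\vert$. For $Y=L^{-1}m\mathbf{1}$ we also have
\begin{equation*}
	(\gamma^{\ast}T,Y)=\tr(m^{-1}\gamma m\mathbf{1})\ll1.
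\end{equation*}
As $(\det\Im Z)^{k/2}F(Z)$ is bounded, Parseval's identity on $\Im Z=Y$ gives
\begin{equation*}
	\mathcal{M}\,\vert c_F(T)\vert^2\ll\sum_{T'}\vert c_F(T')\vert^2e^{-4\pi(T',Y)}\ll(\det Y)^{-k}=(\det T)^k,
\end{equation*}
which is \eqref{eq:gain}.

Finally, we insert \eqref{eq:loss} into \eqref{eq:first} and multiply by the square of \eqref{eq:gain}. The factor $\mathcal{M}$ cancels and we are left with $H(T)^6\ll L^{-\lambda_J/5+\epsilon}$.
\end{proof}

\begin{remark}
Expanding closed horospheres equidistribute. For $F\neq0$ Parseval's identity therefore gives $\sum_T\vert c_F(T)\vert^2e^{-4\pi\tr(T)/L}\gg L^{rk}$ as $L\to\infty$. There are only $O(L^d)$ indices of trace at most $L$, so for forms of large weight \eqref{eq:eta} fails when $\eta>\frac{d}{2r}$. This barrier equals $\frac{r}{2}$ for Hermitian forms and $r-\frac{1}{2}$ for quaternion Hermitian forms. Theorem~\ref{th:tube} thus determines the order of growth of the best exponent, but not its leading constant.
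\end{remark}

\begin{remark}\label{rem:lorentz}
For the domain of ${\rm O}(2,d)$ we have $r=2$ and $\alpha=d-2$, so that $\lambda_J=3$ for all $d$. A bounded saving is unavoidable in this family. For $d>4$ the additive lifts of \cite[Theorem~14.3]{Bc} satisfy $\vert c_F(pT)\vert\gg p^{k-1}$ for a suitable fixed $T$ and large primes $p$, whereas Hecke's bound is $O(p^k)$.
\end{remark}

\end{document}
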